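# Cocycle superrigidity for factor of IID processes on a-T-menable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa conjectured that the Bernoulli shifts of a nonamenable group with vanishing first $\ell^2$-Betti number are cocycle superrigid. We prove this, for all measurable cocycles into countable groups, for every finitely generated group with the Haagerup property. These shifts are therefore orbit equivalence superrigid. Moreover, the Bernoulli orbit relation of *every* finitely generated nonamenable Haagerup group has trivial fundamental group.

The proof is probabilistic. We sweep the Cayley graph with a slowly varying Gaussian field, and show that Russo's formula holds along the sweep with almost no loss at infinity. We apply this once to entropy and once to the dimension of the cycle space. No soficity, integrability or finite entropy assumption is needed.

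## 1. Introduction and results

Let $\Gamma$ be an infinite group with identity $o$ and a finite symmetric generating set $S\not\ni o$. Let $G$ be the Cayley graph, $d=|S|$ its degree, and $\varrho$ the spectral radius of simple random walk. Let $X=(X_x)_{x\in\Gamma}$ be IID labels from any standard probability space. An equivariant measurable function of $X$ is a **factor of IID (FIID)**. We use the Mass Transport Principle freely; see [LP].

An **FIID cocycle** into a countable group $\Lambda$ is an equivariant family of random elements $c(x,y)=c(x,y;X)\in\Lambda$ with $c(x,y)c(y,z)=c(x,z)$. The usual cocycle of the Bernoulli shift is $(g,X)\mapsto c(g^{-1},o;X)$. The cocycle is **trivial** if
$$c(x,y)=b(x)^{-1}\,\theta(x^{-1}y)\,b(y)$$
for a homomorphism $\theta:\Gamma\to\Lambda$ and an FIID $b$. **Cocycle superrigidity** means that all cocycles are trivial. Informally, a random function whose increments are FIID must itself be FIID, up to a global constant and a deterministic slope.

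Popa proved superrigidity for Kazhdan groups [Po1] and for nonamenable products of infinite groups [Po2]. It was extended to $L^2$-rigid groups [PS] and to nonamenable inner amenable groups [TD], and a relative version is invariant under measure equivalence [BTD]. **Popa's conjecture** predicts it for every nonamenable group whose first $\ell^2$-Betti number $\beta_1(\Gamma)$ vanishes; see [Io, Problem IV]. If $\beta_1(\Gamma)>0$, there are non-trivial circle-valued cocycles [PS].

Csóka, Mester and Pete [CMP] looked for a probabilistic approach to the theorem of Chifan and Ioana [ChI], which grew out of Popa's theory, and for new obstructions to being an FIID. Their main tool was the entropy inequality of [CHV]. Here we follow that programme for Popa's conjecture itself.

A group has the **Haagerup property**, or is **a-T-menable**, if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity [CCJJV]. This is a strong negation of property (T).

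**Theorem 1.1 (Cocycle superrigidity).** *Let $\Gamma$ be a finitely generated nonamenable group with the Haagerup property and $\beta_1(\Gamma)=0$. Then every FIID cocycle into any countable group is trivial.*

Examples include all lattices in $SO(n,1)$ for $n\ge3$ and in $SU(n,1)$ for $n\ge2$, and all groups $\mathbb F_n\rtimes\mathbb Z$ with $n\ge2$. Another is $\mathbb Z\wr\mathbb F_2$, which is a-T-menable by [CSV] and was singled out as an open case in [PS].

**Corollary 1.2 (Orbit equivalence).** *Let $\Gamma$ be finitely generated, nonamenable and a-T-menable, and consider a Bernoulli shift of $\Gamma$ with non-trivial base.*

**(a)** *Suppose that $\beta_1(\Gamma)=0$ and that $\Gamma$ has no non-trivial finite normal subgroup. If a free p.m.p. action of any countable group is orbit equivalent to the shift, then the two groups are isomorphic and the actions are conjugate.*

**(b)** *Whatever the value of $\beta_1(\Gamma)$, the orbit relation has trivial fundamental group: it is not isomorphic to its restriction to any set of measure in $(0,1)$.*

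A recent preprint [Zh] proves that Bernoulli crossed products of nonamenable groups have a unique Cartan subalgebra. Together with it, (a) gives $W^*$-superrigidity, and (b) gives triviality of the fundamental group of the $\mathrm{II}_1$ factor. We do not use [Zh] elsewhere.

Theorem 1.1 follows from a quantitative statement. Let $X^t$ be obtained from $X$ by resampling each label independently with probability $t$, and put
$$\delta_t(g):=\mathbb P\big(c(o,g;X)\ne c(o,g;X^t)\big),\qquad \bar\delta_t:=\frac1d\sum_{s\in S}\delta_t(s).$$

**Theorem 1.3 (Local noise stability implies global).** *Under the assumptions of Theorem 1.1, every FIID cocycle into a countable group satisfies, for all $t$,*
$$\sup_{g\in\Gamma}\delta_t(g)\le\frac{2\,\bar\delta_t}{1-\varrho}.$$

The pairs on which the cocycle survives the noise form an FIID partition of $\Gamma$ with small boundary. On a Kazhdan group, such a partition automatically has a giant class; compare the high degree clusters of [CMP]. On a Haagerup group, invariant partitions with small boundary need not have one. Theorem 1.3 says that those coming from cocycles do.

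Here is the idea. Reveal the edges in the order given by a slowly varying field. If $\beta_1=0$, then after contracting a forest, almost every edge closes a finite cycle when it arrives. Hence, after a change of gauge, the cocycle is determined by the labels in the remote past and a process of tiny entropy. An entropy inequality shows that these data say almost nothing about the labels near the origin. So we can resample those labels while keeping the cocycle fixed up to a coboundary, and the spectral gap makes the coboundary small.

Several ingredients have precedents:

- Entropy along a random order appears in [Kie, CHV].
- The slow sweep is inspired by spatial coupling and the area theorem of coding theory [KRU].
- The pivots of Lemma 3.3 come from minimal spanning forests [LPS].
- Kerr and Li [KL] related sparse connected subgraphs to entropy under Shannon orbit equivalence.
- Step 4 in Section 4 is Montanari's pinning argument [Mon], used in the spirit of [Hay].
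- The passage from Theorem 1.3 to the other results follows Popa [Po1]; see also [Fur].

We do not settle the conjecture for non-discrete targets, nor for all groups.

**Question 1.4.** Can the Haagerup property be removed from Theorem 1.3? We use it only in Lemma 3.1.

Section 2 deduces Theorem 1.1 and Corollary 1.2 from Theorem 1.3. Section 3 contains the lemmas on the sweep, and Section 4 proves Theorem 1.3.

## 2. Proofs of the general reduction and its corollary

**Proof of Theorem 1.1.** Say that an equivariant $\Lambda$-valued process $b$ *joins* $c$ to $\tilde c$ if $c(x,y)=b(x)\tilde c(x,y)b(y)^{-1}$ for all $x,y$.

First, extra randomness can be removed. Suppose that $c,\tilde c$ are FIIDs, joined by a process $b$ that also uses independent IID labels $U$. Let $b'$ be computed with an independent copy of $U$. The event $\{b(o)=b'(o)\}$ is invariant, and it has positive probability because $\Lambda$ is countable. By ergodicity $b=b'$, so $b$ does not depend on $U$.

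By measurability, $\bar\delta_t\to0$ as $t\to0$. Theorem 1.3 thus gives $t=1/k$ with $\alpha:=1-\sup_g\delta_t(g)>1/2$. Write $c=c(X)$ and $\tilde c=c(X^t)$. Consider the Hilbert space of square-integrable equivariant $\ell^2(\Lambda)$-valued functions $(\zeta_x)$ of $(X,X^t)$. The formula
$$(\pi_g\zeta)_o(\lambda)=\zeta_g\big(c(o,g)^{-1}\lambda\,\tilde c(o,g)\big)$$
defines a unitary representation. The constant vector $\mathbf 1_{\{1\}}$ has matrix coefficients $1-\delta_t(g)\ge\alpha$.

The shortest vector $\zeta$ in the closed convex hull of its orbit is invariant and nonnegative, with $\sum_\lambda\zeta_o(\lambda)\le1$ and $\mathbb E\zeta_o(1)\ge\alpha$. By ergodicity, $\max_\lambda\zeta_x(\lambda)$ is a constant, at least $\alpha$. Since $\alpha>1/2$, the maximizer $b(x)$ is unique, and it joins $c$ to $\tilde c$.

Now let $X,X',X''$ be independent copies. Colour $\Gamma$ with $k$ uniform IID colours, and replace $X$ by $X'$ one colour at a time. Each step has the law of $(X,X^t)$. Composing the resulting processes and removing the colours, we get $b(X,X')$ joining $c(X)$ to $c(X')$.

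The product $b(X,X')b(X',X'')$ joins $c(X)$ to $c(X'')$, so it does not depend on $X'$. Fixing a generic $X''$ gives $b(o;X,X')=\phi(X)\psi(X')^{-1}$ for some measurable $\phi,\psi$. Extending these equivariantly,
$$\phi_x(X)^{-1}c(x,y;X)\phi_y(X)=\psi_x(X')^{-1}c(x,y;X')\psi_y(X').$$
The two sides are independent, hence deterministic. A deterministic cocycle is given by a homomorphism. ∎

**Proof of Corollary 1.2.** If $\beta_1(\Gamma)>0$, then (b) follows from [Gab]: restricting to a set of measure $t$ divides the finite invariant $\beta_1$ by $t$. So assume $\beta_1=0$.

Let $T$ be an isomorphism from the Bernoulli relation to the orbit relation of a free p.m.p. $\Lambda$-action restricted to a set of measure $t\le1$. Apply Theorem 1.1 to the cocycle defined by $T(gX)=w(g,X)T(X)$. We get a map $T'(X)=b(X)T(X)$ with $T'(gX)=\theta(g)T'(X)$.

By freeness, the fibres of $T'$ are the orbits of $\ker\theta$. On each level set of $b$, the map $T'$ is injective and multiplies the measure by $t$. Hence $\ker\theta$ is finite, and the image of $T'$ has measure $t/|\ker\theta|$.

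In (a), we have $t=1$ and $\ker\theta$ is trivial. So $T'$ is a measure isomorphism taking orbits onto orbits, and $\theta$ is onto.

In (b), the image of $T'$ is invariant under the infinite subgroup $\theta(\Gamma)\le\Gamma$, so it is conull by mixing. Thus $t=|\ker\theta|\ge1$. ∎

## 3. Using a slow Gaussian field

Russo's formula can fail for a monotone function of infinitely many coordinates, since the function may increase without any coordinate being pivotal. On a Haagerup group, we can make this loss small.

The setting is as follows. Let $f$ be a random real function on $\Gamma$. We have countably many **items** $i$, with nonempty finite windows $N_i\subset\Gamma$, and each vertex lies in finitely many windows. Given constants $\xi_{i,x}$, item $i$ arrives at time
$$T_i:=\max_{x\in N_i}\big(f(x)+\xi_{i,x}\big).$$
We assume these times are a.s. distinct, and put $A(u):=\{i:T_i<u\}$.

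A Borel function $\Phi(A)=\Phi(A,f)\in[0,M]$ of a set of items is **admissible** if:

- it is increasing in $A$, and continuous along increasing unions;
- for fixed $A$, it is a nonincreasing function of the differences $(f(x)-f(o))_{x\in\Gamma}$.

**Lemma 3.1 (Russo's formula with a small loss).** *Let $\Gamma$ be a-T-menable, $B\subset\Gamma$ finite, and $\gamma>0$. There is an invariant centred Gaussian field $f$, with a.s. distinct values and with $\mathbb E(f(x)-f(o))^2\le1$ for $x\in B$, such that for all items, all admissible $\Phi$ and all $a<b$,*
$$\mathbb E\big[\Phi(A(f(o)+b))-\Phi(A(f(o)+a))\big]\le\mathbb E\sum_i\big[\Phi(A(T_i)\cup\{i\})-\Phi(A(T_i))\big]+\gamma M(b-a).\tag{3.1}$$

We call such a field **$(B,\gamma)$-slow**. The variance bound on $B$ does not depend on $\gamma$, so in applications we can choose $b-a$ before $\gamma$.

**Proof.** Take a positive definite $\varphi:\Gamma\to[0,1]$ vanishing at infinity, with $\varphi(o)=1$ and $1-\varphi<\gamma^2/2$ on $B$. Mixing in a little of $\mathbf 1_{\{o\}}$, we may assume $\varphi<1$ off $o$. Let $f$ have covariance $\gamma^{-2}\varphi(x^{-1}y)$.

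The field $f-f(o)\varphi$ is independent of $f(o)$. Comparing two one-dimensional Gaussians gives
$$d_{\rm TV}(f,\ f+2\sigma\varphi)\le\gamma\sigma\qquad\text{for }\sigma>0.\tag{3.2}$$
Call an item *near* if its window meets the finite set $\{\varphi>1/2\}$, and *far* otherwise. There are finitely many near items.

Write $A_u=A(f(o)+u)$, and cut $[a,b)$ into $2^m$ intervals $[u,u+\sigma)$. Pass from $A_u$ to $A_{u+\sigma}$ in two moves. First add the near items, obtaining a set $A_u'$. Then add the far ones.

Replacing $f$ by $f+2\sigma\varphi$ lowers each difference $f(x)-f(o)$ by $2\sigma(1-\varphi(x))\ge0$. So no $T_i-f(o)$ increases, and for far items it drops by at least $\sigma$. Therefore $\Psi(f):=\Phi(A'_u,f)$ satisfies
$$\Psi(f+2\sigma\varphi)\ge\Phi(A_{u+\sigma},f).$$
By (3.2), the second move increases $\mathbb E\Phi$ by at most $\gamma M\sigma$. All second moves together contribute at most $\gamma M(b-a)$.

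For large $m$, each interval contains at most one near arrival. By continuity along increasing unions, the total increment of the first moves converges a.s. to the sum in (3.1) restricted to near items. It is bounded by $M$, so its expectation converges too. ∎

The first application is to entropy. We write $H$ for entropy and $I$ for mutual information, in nats. A subscript, as in $I_Y$, means that the quantity is computed in the conditional law given $Y$, so it is a random variable.

**Lemma 3.2 (Small entropy implies little information).** *Let $\Gamma$ be a-T-menable. Let $Z$ be IID and independent of an invariant process $Y$. Let $r$ be a real-valued factor of $Y$ with distinct values, and $W$ a finite-valued factor of $(Y,Z)$. Then*
$$\mathbb E\,I_Y\big(Z_o\,;\,W,\,Z_{\{r<r(o)\}}\big)\le H(W_o).$$

**Proof.** The left side is the supremum of the quantities
$$Q=\mathbb E\,I_Y\big(\bar Z_o\,;\,W_D,\,\bar Z_{D\cap\{r<r(o)\}}\big),$$
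over finite $D\subset\Gamma$ and finite quantizations $\bar Z$ of the labels. Fix these. Both $Q$ and $H(W_o)$ are continuous under convergence of $W_o$ in probability, and refining the quantization only increases $Q$. So we may assume that $Z=\bar Z$ is finite-valued, and that $W_x$ is a function of $Y$ and $Z_{xN}$ for a finite $N\ni o$.

Let $f$ be $(DN,\gamma)$-slow and let $U_x$ be IID uniform on $[0,1]$, independent of each other and of $(Y,Z)$. Reveal $Z_x$ at time $\tau_x$ and $W_x$ at time $T_x$, where
$$\tau_x=f(x)+Kr(x),\qquad T_x=\max_{y\in xN}\tau_y+U_x.$$
Given $\varepsilon>0$, choose $K$ and then $L$, both independently of $\gamma$, so that with probability at least $1-\varepsilon$,
$$D\cap\{r<r(o)\}\subset\{\tau<\tau_o\}\quad\text{and}\quad D\subset A(\tau_o+L).$$

Let $*$ denote conditioning on $(Y,U,f)$. For fixed $(Y,U)$, the function
$$\Phi(A)=I_*\big(Z_o\,;\,W_A,\,Z_{\{\tau<\tau_o\}}\big)$$
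is admissible with $M=H(Z_o)$. Moreover $\Phi(A(\tau_o))=0$, because every $W_x$ with $T_x<\tau_o$ is determined by $Y$ and $Z_{\{\tau<\tau_o\}}$. By (3.1), the chain rule and mass transport,
$$\begin{aligned}Q-(\varepsilon+\gamma L)M&\le\mathbb E\sum_xI_*\big(Z_o;W_x\,\big|\,W_{\{T<T_x\}},Z_{\{\tau<\tau_o\}}\big)\\&=\mathbb E\sum_yI_*\big(Z_y;W_o\,\big|\,W_{\{T<T_o\}},Z_{\{\tau<\tau_y\}}\big).\end{aligned}$$
Each term of the last sum is at most the drop at $u=\tau_y$ of the decreasing function
$$u\mapsto H_*\big(W_o\,\big|\,W_{\{T<T_o\}},Z_{\{\tau<u\}}\big).$$
The $\tau_y$ are distinct, so the expected sum is at most $H(W_o)$. Let $\gamma\to0$ and then $\varepsilon\to0$. ∎

The second application is to cycles. From now on the edge set is $E=\Gamma\times S$, where $(x,s)$ joins $x$ to $xs$. So neighbours are joined by two parallel edges, and $\Gamma$ acts freely on $E$. The **density** of an invariant edge set is the expected number of its edges of the form $(o,s)$.

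For $A\subset E$, let $P_A$ be the projection of $\ell^2(E)$ onto the closed span of the finite oriented cycles in $A$. The kernel of the boundary map has von Neumann dimension $d-1$, so by the definition of $\beta_1$,
$$\sum_{s\in S}\|P_E\mathbf 1_{(o,s)}\|^2=d-1-\beta_1(\Gamma).\tag{3.3}$$

**Lemma 3.3 (Few pivots).** *Let $\Gamma$ be a-T-menable with $\beta_1(\Gamma)=0$. For every $p\in(0,1)$ there is $\eta>0$ with the following property.*

*Suppose we have a jointly invariant triple: a spanning forest $\mathfrak F$ of density $1-p$ with finite trees, a set of* good *edges, and a set of* cheap *edges. Suppose that each edge is good with probability at least $1-\eta$. Fix a finite $N\ni o$ and $h>0$.*

*Independently, take IID uniform $U_e\in[0,1]$ and a $(B,\gamma)$-slow field $f$, with $B$ large enough and $\gamma$ small enough. The items are the good edges $e=(x,s)\notin\mathfrak F$, with*
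$$T_e=\max_{xN}f+U_e+h\,\mathbf 1\{e\text{ is not cheap}\}.$$
*Call an item $e$ a* **pivot** *if its endpoints are not connected in $\mathfrak F\cup A(T_e-\sigma)$. Then, for some $\sigma>0$, the pivots have density at most $3p$.*

**Proof.** By (3.3), there is a finite $E_0\subset E$ with $\sum_s\|P_{E_0}\mathbf 1_{(o,s)}\|^2\ge d-1-p/3$. Let $\eta=p/(6d|E_0|)$.

The tree of $o$ is finite and independent of $f$. So we can choose $B$ and then $L$, independently of $\gamma$, such that the following two events hold together with probability at least $1-p/(3d)$:

- $E_0\subset\mathfrak F\cup A(f(o)+L)$;
- no edge of $A(f(o)-L)$ touches the tree of $o$.

Condition on everything except $f$, and apply (3.1) to
$$\Phi(A)=\sum_s\|P_{\mathfrak F\cup A}\mathbf 1_{(o,s)}\|^2\in[0,d].$$
On the two events above, $\Phi$ grows from $0$ to at least $d-1-p/3$ between the times $f(o)-L$ and $f(o)+L$. If $2\gamma dL\le p/3$, the expected sum of the increments in (3.1) is therefore at least $d-1-p$.

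An arriving edge enlarges the cycle space by one dimension if it closes a finite cycle, and leaves it unchanged otherwise. Its increments, summed over all choices of the root, thus add up to $1$ or $0$ respectively. By mass transport, the items that close a cycle have density at least $d-1-p$.

All items together have density at most $d-1+p$, so the remaining ones have density at most $2p$. Since paths are finite, the set of pivots decreases to this remaining set as $\sigma\downarrow0$. ∎

We also need a simple fact about nonamenable graphs.

**Lemma 3.4 (Dense percolations grow fast).** *If $\Gamma$ is nonamenable, there is $C=C(G)$ such that the following holds. For an invariant bond percolation $\omega$ in which each edge is closed with probability at most $\eta$, the intrinsic balls satisfy*
$$\limsup_{n\to\infty}\mathbb P\big(|B_\omega(o,n)|\le n^3\big)\le C\eta.$$

**Proof.** Let $m_x$ be the average of the uniform measures on $B_\omega(x,j)$ for $1\le j\le n$. Put $\chi_x=(1-n^{-1/2}\log|B_\omega(x,n)|)_+$. If $x,y$ are joined by an open edge, then $|\chi_x-\chi_y|\le n^{-1/2}\log(d+1)$, and
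$$\|m_x-m_y\|_1\le\frac2n\sum_{j=1}^n\log\frac{|B_\omega(x,j+1)|}{|B_\omega(x,j-1)|}\le\frac4n\log|B_\omega(x,n+1)|.$$
The last expression is $O(n^{-1/2})$ when $\chi_x>0$. Hence $\|\chi_xm_x-\chi_ym_y\|_1=O(n^{-1/2})$.

So $\ell=\mathbb E[\chi_om_o]\in\ell^1(\Gamma)$ satisfies $\|\ell-s\ell\|_1\le2\eta+O(n^{-1/2})$ for $s\in S$. By Reiter's criterion for nonamenability,
$$\mathbb E\chi_o=\|\ell\|_1\le C\eta+O(n^{-1/2}).$$
On the event in the lemma, $\chi_o\ge1-3n^{-1/2}\log n$, and the claim follows. ∎

## 4. Using entropy to resample the labels

**Proof of Theorem 1.3.** Fix $t$, $g\in\Gamma$ and $\varepsilon>0$. Constants in $O(\cdot)$ depend only on $G$.

We generate the labels as follows. Let $X^0$ and $Z$ be independent copies of the label process, and let $J\subset\Gamma$ be an independent Bernoulli($t$) set. Put $X=Z$ on $J$ and $X=X^0$ off $J$. Resampling all of $Z$ then produces a pair with the law of $(X,X^t)$.

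Choose a finite $F\subset\Gamma$ such that each $c(o,y)$, for $y\in S\cup\{g\}$, agrees with a function of $X_F$ with probability at least $1-\varepsilon$.

**Step 1: a change of gauge.** Take a finite symmetric $\Lambda_0\subset\Lambda$ containing $1$, such that $\mathbb P(c(o,s)\notin\Lambda_0)\le\eta_0$ for all $s\in S$. Here $\eta_0$ is a small parameter. Let $\omega$ be the set of edges on which $c$ takes a value in $\Lambda_0$.

For a large $n$, declare each vertex a *seed* independently with probability $p=n^{-2}$. Give length $1$ to the edges of $\omega$ and length $n+1$ to the others. Each non-seed $x$ selects an edge $(x,s)$ that begins a shortest path to the set of seeds, breaking ties by a fixed order on $S$.

The selected edges form a spanning forest $\mathfrak F$ of density $1-p$, determined by $\omega$ and the seeds. Each tree contains exactly one seed, so it is finite by mass transport. Let $\pi(x)$ be the seed in the tree of $x$, and put
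$$a(x):=c(\pi(x),x),\qquad c'(x,y):=a(x)c(x,y)a(y)^{-1}=c(\pi(x),\pi(y)).$$
The cocycle $c'$ equals $1$ on $\mathfrak F$.

Call an edge $e$ **cheap** if $c'(e)$ lies in the product set $\Lambda_0^{2n+1}$. This holds whenever $e\in\omega$ and both endpoints are within $\omega$-distance $n$ of a seed. By Lemma 3.4, each edge is cheap with probability at least $1-\varepsilon$, provided that $\eta_0$ is small and $n$ is large.

**Step 2: a process of small entropy.** Write $Y^0=(X^0,J,\text{seeds})$. Let $\eta\le\varepsilon$ be small enough for Lemma 3.3. Choose a finite $N\ni o$ and an equivariant guess for $c'(x,xs)$ that depends only on $(Y^0,Z_{xN})$ and is correct with probability at least $1-\eta$. Call the edge $(x,s)$ **good** if the guess is correct.

Choose $h\ge1/\varepsilon$ so large that, for every slow field with $B\supset N\cup F\cup S$, the event
$$\Omega_0:=\Big\{1+\max_{x\in N\cup F}|f(x)-f(o)|\le h/3\Big\}$$
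has probability at least $1-\varepsilon$. Apply Lemma 3.3 with such a $B$, obtaining $U$, $f$, $\sigma$ and the pivots. Call the cheap pivots **recorded**.

Take a finite $\Lambda_1\subset\Lambda$ with $\mathbb P(a(o)\notin\Lambda_1)\le\varepsilon$. Put $\bar a(x)=a(x)$ if $a(x)\in\Lambda_1$, and $\bar a(x)=\dagger$ otherwise. Let $V_x$ be fresh IID uniform labels, and set $Y=(Y^0,U,f,V)$. This process is independent of $Z$.

Let $W'_x$ list the following for each edge $e=(x,s)$:

- whether $e\in\omega$;
- whether $e$ is good;
- the value $c'(e)$ if $e$ is recorded, and a blank otherwise.

Let $W_x$ consist of $W_x'$ together with $\bar a(x)$ if $V_x<q_0$, and a blank otherwise. With $\mathsf h$ the binary entropy,
$$H(W_o)\le d\Big[\mathsf h(\eta_0)+\mathsf h(\eta)+\mathsf h(3p)+3p(2n+1)\log|\Lambda_0|\Big]+\mathsf h(q_0)+q_0\log(|\Lambda_1|+1).$$
Recall that $p=n^{-2}$. Choosing $\eta_0,n,\eta,q_0$ in this order, we can ensure that
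$$H(W_o)\le\varepsilon^2/|F|.\tag{4.1}$$

**Step 3: choosing a band.** For $u\in\mathbb R$ and $q\le q_0$, consider the invariant $\sigma$-field
$$\mathcal G_{u,q}:=\sigma\big(Y,\ W',\ Z_{\{f<u\}},\ \bar a_{\{V<q\}}\big).$$
Call an edge $(x,s)$ *known* if it lies in $\mathfrak F$, or is recorded, or is good with $\max_{xN}f<u$. Write $x\approx y$ if $x$ and $y$ are connected by known edges. The relation $\approx$, and the values $c'(x,y)$ for $x\approx y$, are $\mathcal G_{u,0}$-measurable.

We claim that every item $e$ with $T_e<u+h$ has $\approx$-equivalent endpoints. If $T_e<u$, or if $e$ is not cheap, then $f<u$ on its window, so $e$ is known. If $e$ is a cheap pivot, it is also known. In the remaining case, its endpoints are joined by a path made of edges of $\mathfrak F$ and items that arrived before $T_e-\sigma$. The claim follows by induction on $\lfloor(T_e-u)/\sigma\rfloor$.

Define the band
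$$D_u:=\{x:\ h/3<f(x)-u<2h/3\}.$$
On $\Omega_0\cap\{o\in D_u\}$, the claim gives $o\approx s$ whenever $(o,s)$ is good and cheap. On the same event we have $f>u$ on $F$. So the chain rule, applied in the order given by $f$, yields
$$I_Y\big(Z_F\,;\,W,Z_{\{f<u\}}\big)\le\mathcal I:=\sum_{x\in F}I_Y\big(Z_x\,;\,W,Z_{\{f<f(x)\}}\big).$$
By Lemma 3.2 with $r=f$, and by (4.1), we have $\mathbb E\mathcal I\le\varepsilon^2$.

Let $\Delta_{u,q}$ be the total variation distance between the law of $Z_F$ and its conditional law given $\mathcal G_{u,q}$. By Pinsker's inequality, $\mathbb E[\Delta_{u,q}\mid Y]\le\sqrt{\mathcal I}$ on $\Omega_0\cap\{o\in D_u\}$.

The random variable
$$\Theta:=\sqrt{\mathcal I}+\mathbf 1_{\Omega_0^c}+\sum_s\mathbf 1\{(o,s)\text{ is not both good and cheap}\}$$
does not depend on $u$, and $\mathbb E\Theta=O(\varepsilon)$. Furthermore,
$$\int\mathbf 1\{o\in D_u\}\,du=\frac h3,\qquad\int\mathbf 1\{o\in D_u,\ s\notin D_u\}\,du\le|f(s)-f(o)|.$$
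Since $\mathbb E|f(s)-f(o)|\le1\le\varepsilon h$, averaging over $u$ gives a value $u$ for which
$$\mathbb E\Big[\Theta+\sum_s\mathbf 1\{s\notin D_u\}\ \Big|\ o\in D_u\Big]=O(\varepsilon).$$
Fix this $u$ and put $D=D_u$. For all $q\le q_0$ we then have
$$\mathbb E\Big[\Delta_{u,q}+\sum_s\mathbf 1\{s\notin D\text{ or }o\not\approx s\}\ \Big|\ o\in D\Big]=O(\varepsilon).\tag{4.2}$$

**Step 4: pinning.** The function $\psi(q)=H(\bar a(o)\mid\mathcal G_{u,q})$ is bounded and decreasing, so it has a finite derivative at some $q\in(0,q_0)$. Fix this $q$ and write $\mathcal G=\mathcal G_{u,q}$.

Suppose we vary the threshold for $V_y$ separately at finitely many sites $y\ne o$. The conditional entropy is multi-affine in these thresholds. At $q$, its partial derivatives are $-I(\bar a(o);\bar a(y)\mid\mathcal G)/(1-q)$. Raising all thresholds lowers the entropy at least as much as raising finitely many. Hence
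$$\sum_{y\ne o}I\big(\bar a(o);\bar a(y)\mid\mathcal G\big)\le-\psi'(q)<\infty.\tag{4.3}$$

**Step 5: two copies.** Let $\tilde Z$ be a conditionally independent copy of $Z$ given $\mathcal G$. The triple $(Y,Z,\tilde Z)$ is invariant. A tilde denotes an object computed from $(Y,\tilde Z)$. All $\mathcal G$-measurable objects agree in the two copies, so
$$a(x)c(x,y)a(y)^{-1}=c'(x,y)=\tilde a(x)\tilde c(x,y)\tilde a(y)^{-1}\qquad\text{whenever }x\approx y.\tag{4.4}$$

The event $\{o\in D\}$ depends only on $f$, so it is independent of $(Y^0,Z)$, and also of $(Y^0,\tilde Z)$. Conditionally on it, (4.2) shows that the law of $(Y^0,Z_F,\tilde Z_F)$ is within $O(\varepsilon)$ of the product law. By the choice of $F$,
$$\mathbb P\big(c(o,y)\ne\tilde c(o,y)\mid o\in D\big)=\delta_t(y)+O(\varepsilon)\qquad\text{for }y\in S\cup\{g\}.\tag{4.5}$$

**Step 6: the spectral gap.** We show that $a(o)=\tilde a(o)$ is likely on $\{o\in D\}$. Let $\Lambda$ act on $\ell^2(\Lambda)$ by conjugation.

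If $x\in D$ and $a(x),\tilde a(x)\in\Lambda_1$, let $w_x\in\ell^2(\Lambda)$ be the point mass at $a(x)\tilde a(x)^{-1}$. Otherwise let $w_x=0$. Put $v_x=w_x-\mathbb E[w_x\mid\mathcal G]$ and
$$k(x,y):=\mathbb E\big[\mathbf 1\{x\approx y\}\,\langle v_x,\ c'(x,y)\cdot v_y\rangle\big].$$
This kernel is invariant. It is positive semidefinite, because the integrand is a Gram matrix on each $\approx$-class.

Given $\mathcal G$, the vector $w_x$ is a function of the two copies of $\bar a(x)$. The conditional mutual information between these pairs at $o$ and at $y$ is twice that of a single copy. Since $\langle w_o,c'(o,y)\cdot w_y\rangle\in[0,1]$, Pinsker's inequality gives
$$k(o,y)^2\le I\big(\bar a(o);\bar a(y)\mid\mathcal G\big).$$
So $k(o,\cdot)\in\ell^2(\Gamma)$ by (4.3). Its average under $m$ steps of simple random walk is therefore at most $\|k(o,\cdot)\|_2\,\varrho^m$.

These averages are the moments of the spectral measure of the random walk operator in the representation defined by $k$. That measure is thus supported in $[-\varrho,\varrho]$, and
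$$(1-\varrho)\,k(o,o)\le\frac1d\sum_s\big(k(o,o)-k(o,s)\big).\tag{4.6}$$

To bound the right side, write
$$2\big(k(o,o)-k(o,s)\big)=\mathbb E\Big[\mathbf 1_{o\approx s}\|v_o-c'(o,s)\cdot v_s\|^2+\mathbf 1_{o\not\approx s}\big(\|v_o\|^2+\|v_s\|^2\big)\Big].$$
Conditional centring decreases second moments, so replacing $v$ by $w$ gives an upper bound.

Let $\mathcal E_s$ be the event that $o,s\in D$, that $o\approx s$, that $c(o,s)=\tilde c(o,s)$, and that $a,\tilde a$ lie in $\Lambda_1$ at both $o$ and $s$. On $\mathcal E_s$, (4.4) gives $w_o=c'(o,s)\cdot w_s$. Off $\mathcal E_s$, the integrand is at most $\mathbf 1_{o\in D}+\mathbf 1_{s\in D}$, since the vectors $w$ are nonnegative. By invariance, the symmetry of $S$, (4.2) and (4.5), the right side of (4.6) is at most
$$\frac1d\sum_s\mathbb P(o\in D,\ \mathcal E_s^c)\le\big(\bar\delta_t+O(\varepsilon)\big)\,\mathbb P(o\in D).$$

For the left side, let $\nu$ be the conditional law of $a(o)$ given $\mathcal G$, restricted to $\Lambda_1$. On $\{o\in D\}$, the vector $\bar w=\mathbb E[w_o\mid\mathcal G]$ has entries
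$$\bar w(\lambda)=\sum_{\lambda'}\nu(\lambda\lambda')\nu(\lambda')\le\bar w(1),$$
by Cauchy–Schwarz. The entries sum to at most $1$, so $\|\bar w\|^2\le\bar w(1)$. Hence
$$k(o,o)=\mathbb E\big[\|w_o\|^2-\|\bar w\|^2\big]\ge\mathbb P\big(o\in D,\ a(o)\ne\tilde a(o)\big)-2\varepsilon\,\mathbb P(o\in D).$$
Substituting both bounds into (4.6),
$$\mathbb P\big(a(o)\ne\tilde a(o)\mid o\in D\big)\le\frac{\bar\delta_t}{1-\varrho}+O(\varepsilon).\tag{4.7}$$

**Step 7: conclusion.** Follow a geodesic from $o$ to $g$, and consider the first step that leaves $D$ or the $\approx$-class of $o$. By (4.2) and invariance,
$$\mathbb P\big(g\notin D\text{ or }o\not\approx g\mid o\in D\big)=O(|g|\varepsilon).$$
If $o\approx g$ and $a=\tilde a$ at both $o$ and $g$, then $c(o,g)=\tilde c(o,g)$ by (4.4). Applying (4.7) at $o$ and at $g$, and then (4.5), we obtain
$$\delta_t(g)\le\frac{2\,\bar\delta_t}{1-\varrho}+O\big((1+|g|)\varepsilon\big).$$
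Letting $\varepsilon\to0$ finishes the proof. ∎
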